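# The optimal exponent in Dvoretzky's theorem, via an Archimedes theorem for convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge3$ and $n\ge (C/\varepsilon)^{(k-1)/2}\log(2/\varepsilon)$. We prove that every convex body in $\mathbb R^n$ has, through any interior point, a $k$-dimensional section within a factor $1+\varepsilon$ of a Euclidean ball. The cube shows that the exponent $(k-1)/2$ is optimal. When the error is measured by volume, we obtain the exact order for symmetric bodies, with no logarithm. The main tool extends to all convex bodies the representation by uniform vectors on spheres that underlies the negative-moment approach to cube slicing. It also solves the complex Busemann–Petty problem for sections of complex dimension two.

## 1. Introduction

Let $N(k,\varepsilon)$ be the least $N$ such that every real normed space of dimension at least $N$ has a $k$-dimensional subspace at Banach–Mazur distance at most $1+\varepsilon$ from $\ell_2^k$. Dvoretzky's theorem [D] says that this number is finite. How fast does it grow as $\varepsilon\to0$?

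### Previous results

The space $\ell_\infty^n$ gives $N(k,\varepsilon)\ge c_k\varepsilon^{-(k-1)/2}$. V. Milman [M2] observed that Knaster's conjecture would give a matching upper bound, and raised the question of the true dependence on $\varepsilon$. The case $k=2$ is settled there by a topological argument attributed to Gromov. Knaster's conjecture was later disproved by Kashin and Szarek [KS].

For $k\ge3$, the concentration method of Milman [M1], refined by Gordon [G], Schechtman [S] and Paouris–Valettas [PV], gives bounds exponential in $1/\varepsilon$. Bourgain and Lindenstrauss [BL] proved the bound $C_k\varepsilon^{-(k-1)/2}\log(1/\varepsilon)$ for spaces with a symmetric basis.

The best general result I know is the recent polynomial bound of Klartag and Moshe [KM]. Its exponent is $(k+1)/2$, up to a logarithmic factor.

### New results

Write $B^k$ for the Euclidean unit ball and $\kappa_k$ for its volume. Let $\sigma_k(\alpha)$ be the normalized measure of a cap of angular radius $\alpha$ in $S^{k-1}$. All convex bodies contain $0$ in their interior, and $\|\cdot\|_K$ is the gauge of $K$. "Symmetric" means $K=-K$.

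**Theorem 1.** Let $k\ge3$.

**(a)** Let $\varepsilon>0$, and define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1/(1+\varepsilon)$. Then
$$\frac1{2\sigma_k(\alpha)}\le N(k,\varepsilon)\le\frac{2k\log(4k/\alpha)}{\sigma_k(\alpha)}.$$
In particular, for $0<\varepsilon\le1$ and an absolute constant $C$,
$$\Big(\frac1{2\varepsilon}\Big)^{(k-1)/2}\le N(k,\varepsilon)\le\Big(\frac C\varepsilon\Big)^{(k-1)/2}\log\frac2\varepsilon .$$

**(b)** Let $0<\varepsilon\le1$ and $n\ge(C/\varepsilon)^{(k-1)/2}\log(2/\varepsilon)$. For every convex body $K\subset\mathbb R^n$, not necessarily symmetric, there are a $k$-dimensional subspace $E$ and $r>0$ with
$$r(B^n\cap E)\subset K\cap E\subset(1+\varepsilon)r(B^n\cap E).$$

This determines the exponent:
$$\lim_{\varepsilon\to0}\frac{\log N(k,\varepsilon)}{\log(1/\varepsilon)}=\frac{k-1}2 .$$
I do not know whether the factor $\log(2/\varepsilon)$ can be removed, as the strongest form of Milman's question would require. It does disappear when the error is measured by volume.

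**Theorem 2.** Let $n>k\ge3$. Every symmetric convex body $K\subset\mathbb R^n$ has a $k$-dimensional central section $K\cap E$ containing an ellipsoid $\mathcal E$ with
$$\frac{\operatorname{vol}_k(K\cap E)}{\operatorname{vol}_k(\mathcal E)}\le1+C_k\,n^{-2/(k-1)}.$$
For $k=3$ the right side can be taken to be $n/(n-3)$. For the cube, the ratio is at least $1+\frac k4(2n)^{-2/(k-1)}$ for every choice of $E$ and $\mathcal E$.

The method has a further consequence.

**Theorem 3.** Let $n\ge3$, and let $K,L$ be unit balls of complex norms on $\mathbb C^n$. Suppose that $\operatorname{vol}_4(K\cap E)\le\operatorname{vol}_4(L\cap E)$ for every subspace $E$ of complex dimension two. Then $\operatorname{vol}_{2n}(K)\le\operatorname{vol}_{2n}(L)$.

The case $n=3$ is due to Koldobsky, König and Zymonopoulou [KKZ], who also showed that the statement fails for three-dimensional sections of $\mathbb C^4$. To my knowledge the case $n\ge4$ is new. The real problem for sections of dimension 2 and 3 was recently solved in [GBP].

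### The method

Chasapis, Nayar and Tkocz [CNT] treat volumes of sections as negative moments. For the cube they replace each uniform coordinate by a uniform vector $\xi_i$ on $S^2$, of which it is a marginal by Archimedes' theorem. This creates rotational invariance and gives the König–Koldobsky formula
$$\operatorname{vol}_{n-1}\big([-\tfrac12,\tfrac12]^n\cap a^\perp\big)=\mathbb E\Big|\sum_i a_i\xi_i\Big|^{-1},\qquad |a|=1.$$

We show that this replacement needs no product structure. Put
$$\mathcal O_k(K)=\{A\in\mathbb R^{n\times k}:A(B^k)\subset K\}.$$

**Theorem 4 (Archimedes theorem for convex bodies).** Let $K\subset\mathbb R^n$ be a convex body and $k\ge3$. There is a random $n\times k$ matrix $A$ such that:

1. $A\in\mathcal O_k(K)$ almost surely;
2. $AU$ has the same law as $A$ for every orthogonal $k\times k$ matrix $U$;
3. the first $k-2$ columns of $A$ form a uniformly distributed element of $\mathcal O_{k-2}(K)$.

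For $K=[-1,1]^n$, one takes independent rows uniform on $S^{k-1}$. For $k=3$ and symmetric $K$, the theorem says that the uniform measure on $K$ is a mixture of linear images of the uniform measure on $S^2$.

Two other borrowed ideas are used.

- Applying a rearrangement inequality to a random element of $\mathcal O_d(K)$, and treating several bodies simultaneously, come from [KM]. In dimension $d$ this gives the exponent $(d+1)/2$. Theorem 4 supplies two more dimensions at no cost, so we can take $d=k-2$.
- Lemma 5 is a form of the classical fact that the complex Monge–Ampère measure of $\log^+\max_j|\ell_j|$ has normalized mass one. Its formulation through feasible bases, and the use of high powers, were suggested by OpenAI's proof of the symmetric Mahler conjecture [OA].

The statements and methods of [KM] and [OA] are quoted from memory, and no proof below relies on them. The only substantial external result used is the rearrangement inequality stated in Section 4.

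## 2. An identity for complex linear forms

Let $\ell_1,\dots,\ell_N$ be nonzero, pairwise non-proportional linear forms on $\mathbb C^n$ that span the dual space. Call $I\subset\{1,\dots,N\}$ a *basis* if $(\ell_i)_{i\in I}$ is a basis of the dual space. For a basis $I$, define a random vector $y_I\in\mathbb C^n$ by
$$\ell_i(y_I)=\zeta_i\qquad(i\in I),$$
where the $\zeta_i$ are independent and uniform on the unit circle.

**Lemma 5.** $\displaystyle\sum_{I\text{ basis}}\mathbb P\big(|\ell_j(y_I)|\le1\text{ for all }j\big)=1.$

**Proof.** *Step 1: an invariant integral.* Fix an integer $p\ge2$. For $0\le t\le1$ put
$$\psi_0(z)=\sum_{a=1}^n|z_a|^{2p},\qquad\psi_1(z)=\sum_{j=1}^N|\ell_j(z)|^{2p},\qquad\psi=(1-t)\psi_0+t\psi_1 .$$
The polynomial $\psi$ is homogeneous of degree $p$ in $z$ and of degree $p$ in $\bar z$. Also $\psi(z)\ge c|z|^{2p}$ with $c>0$ independent of $t$. This justifies the differentiation and the integrations by parts below.

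Write $\partial_a=\partial/\partial z_a$, $\bar\partial_b=\partial/\partial\bar z_b$ and $H_{ab}=\partial_a\bar\partial_b\psi$. We claim that
$$J(t)=\int_{\mathbb C^n}e^{-\psi}\det H$$
does not depend on $t$.

Let $C^{ab}$ be the cofactor of $H_{ab}$. Up to transposition, $H$ is the Jacobian matrix of $(\bar\partial_b\psi)_b$ in the variables $z$, and also that of $(\partial_a\psi)_a$ in the variables $\bar z$. Cofactor matrices of Jacobians are divergence free, so
$$\sum_a\partial_aC^{ab}=0,\qquad\sum_b\bar\partial_bC^{ab}=0.\tag{1}$$
Euler's identity gives $\sum_cH_{ac}\bar z_c=p\,\partial_a\psi$ and $\sum_b\bar z_b\bar\partial_b\psi=p\psi$. Combining these with $\sum_aC^{ab}H_{ac}=\delta_{bc}\det H$, we get
$$\sum_{a,b}C^{ab}\,\partial_a\psi\,\bar\partial_b\psi=\psi\det H,\qquad\sum_{a,b}C^{ab}H_{ab}=n\det H.\tag{2}$$

Let $\eta=\psi_1-\psi_0$. Integrate by parts twice using (1), and then apply (2):
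$$\begin{aligned}
J'(t)&=\int e^{-\psi}\Big(-\eta\det H+\sum_{a,b}C^{ab}\partial_a\bar\partial_b\eta\Big)\\
&=\int\eta\Big(-e^{-\psi}\det H+\sum_{a,b}C^{ab}\partial_a\bar\partial_be^{-\psi}\Big)\\
&=\int\eta\,\det H\,(\psi-n-1)\,e^{-\psi}.
\end{aligned}$$
The function $\eta\det H$ is homogeneous of degree $2p+n(2p-2)$ on $\mathbb R^{2n}$. Use polar coordinates and substitute $u=\psi$ along each ray. The radial integral becomes a multiple of
$$\int_0^\infty u^n(u-n-1)e^{-u}\,du=0.$$
Hence $J'=0$, and
$$J(1)=J(0)=\Big(\int_{\mathbb C}p^2|w|^{2p-2}e^{-|w|^{2p}}\Big)^n=(\pi p)^n.$$

*Step 2: expansion over bases.* At $t=1$, the Cauchy–Binet formula gives
$$\det H=\sum_{I\text{ basis}}|\det(\ell_i)_{i\in I}|^2\prod_{i\in I}p^2|\ell_i(z)|^{2p-2}.$$
In the term of $J(1)$ indexed by $I$, substitute $w_i=\ell_i(z)$ for $i\in I$. The real Jacobian is $|\det(\ell_i)_{i\in I}|^2$.

The function $\frac p\pi|w|^{2p-2}e^{-|w|^{2p}}$ is the density of $T^{1/(2p)}\zeta$, where $T$ is standard exponential and $\zeta$ is an independent uniform point of the circle. So $J(1)=(\pi p)^n$ reads
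$$1=\sum_{I\text{ basis}}\mathbb E\exp\Big(-\sum_{j\notin I}|\ell_j(y_{I,p})|^{2p}\Big),\tag{3}$$
where $\ell_i(y_{I,p})=T_i^{1/(2p)}\zeta_i$ for $i\in I$, and all the $T_i,\zeta_i$ are independent.

*Step 3: the limit $p\to\infty$.* Almost surely $y_{I,p}\to y_I$. For $j\notin I$ we have $\ell_j(y_I)=\sum_{i\in I}c_i\zeta_i$. At least two of the $c_i$ are nonzero, since the forms are pairwise non-proportional.

Choose $i_0$ with $c_{i_0}\ne0$ and condition on the other $\zeta_i$. Then $\ell_j(y_I)$ is uniform on a circle whose centre is almost surely nonzero. Such a circle meets the unit circle in at most two points, so $\mathbb P(|\ell_j(y_I)|=1)=0$.

The integrand in (3) therefore converges almost surely to the indicator of the event in the lemma. Bounded convergence finishes the proof. ∎

## 3. Proof of Theorem 4

Put $d=k-2$. We use the classical form of Archimedes' theorem: a uniform vector on $S^{k-1}\subset\mathbb R^d\times\mathbb C$ can be written as
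$$\big(u,\sqrt{1-|u|^2}\,\zeta\big),\tag{4}$$
where $u$ is uniform on $B^d$, $\zeta$ is uniform on the unit circle, and the two are independent.

Since $\mathcal O_j(K)=\mathcal O_j(K\cap-K)$ for every $j$, we may assume that $K$ is symmetric.

**Polytopes.** Let $K=\{x:|\langle b_j,x\rangle|\le1,\ j\le N\}$, where the $b_j$ are nonzero, pairwise non-parallel, and span $\mathbb R^n$. Then
$$A\in\mathcal O_k(K)\iff|A^{\mathsf T}b_j|\le1\text{ for all }j.$$
For a basis $I$, let $B_I$ be the $n\times n$ matrix with rows $b_i^{\mathsf T}$, $i\in I$. Let $\Xi$ be an $n\times k$ matrix with independent rows uniform on $S^{k-1}$, and put $A_I=B_I^{-1}\Xi$. Define a finite positive measure on $\mathbb R^{n\times k}$ by
$$\mu(S)=\sum_{I\text{ basis}}\frac{\kappa_d^{\,n}}{|\det B_I|^d}\;\mathbb P\big(A_I\in S\cap\mathcal O_k(K)\big).\tag{5}$$
It is supported on $\mathcal O_k(K)$. It is invariant under right multiplication by orthogonal matrices, because both $\mathcal O_k(K)$ and the law of $\Xi$ are. It remains to compute the marginal of the first $d$ columns.

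Write $A_I=(X,y',y'')$ with $X\in\mathbb R^{n\times d}$, and set $y=y'+iy''\in\mathbb C^n$. By (4), the rows of $B_IX$ are independent and uniform on $B^d$. So $X$ has constant density $|\det B_I|^d\kappa_d^{-n}$ on a set containing $\mathcal O_d(K)$. This density cancels the weight in (5).

If $X\notin\mathcal O_d(K)$, then $A_I\notin\mathcal O_k(K)$. The boundary of $\mathcal O_d(K)$ has measure zero. For $X$ in the interior, define complex linear forms
$$\ell_j^X(z)=\frac{b_j^{\mathsf T}z}{\sqrt{1-|X^{\mathsf T}b_j|^2}},\qquad z\in\mathbb C^n.$$
These forms do not depend on $I$, and they satisfy the hypotheses of Lemma 5. Their bases are the bases of $(b_j)$.

By (4), conditionally on $X$, the values $\ell_i^X(y)$ for $i\in I$ are independent and uniform on the circle. Moreover $|A_I^{\mathsf T}b_j|^2=|X^{\mathsf T}b_j|^2+|b_j^{\mathsf T}y|^2$, so
$$A_I\in\mathcal O_k(K)\iff|\ell_j^X(y)|\le1\text{ for all }j.$$
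Thus the density of the marginal of $\mu$ at $X$ is exactly the sum in Lemma 5, which equals $1$. The marginal is Lebesgue measure on $\mathcal O_d(K)$, and normalizing $\mu$ gives the required law.

**General bodies.** Choose symmetric polytopes $P_1\supset P_2\supset\cdots$ with intersection $K$. The corresponding laws are supported on the compact set $\mathcal O_k(P_1)$, so a subsequence converges weakly. The limit is orthogonally invariant and is supported on $\bigcap_r\mathcal O_k(P_r)=\mathcal O_k(K)$. The sets $\mathcal O_d(P_r)$ decrease to $\mathcal O_d(K)$, which has positive volume, so property 3 also passes to the limit. ∎

## 4. Comparison with the cube

We use the Rogers–Brascamp–Lieb–Luttinger inequality [R, BLL] for indicator functions.

> Let $b_j\in\mathbb R^n$ be finitely many vectors and let $D_j\subset\mathbb R^d$ be compact sets of positive volume. Let $D_j^*$ be the closed centred ball with the same volume as $D_j$. Then
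> $$\operatorname{vol}\{X\in\mathbb R^{n\times d}:X^{\mathsf T}b_j\in D_j\ \forall j\}\le\operatorname{vol}\{X\in\mathbb R^{n\times d}:X^{\mathsf T}b_j\in D_j^*\ \forall j\}.\tag{6}$$

By continuity of measure from above, (6) also holds for countably many $b_j$ that span $\mathbb R^n$.

Let $\tau$ denote the first coordinate of a uniform vector on $S^{k-1}$.

**Proposition 6.** Let $k\ge3$ and let $K_1,\dots,K_m\subset\mathbb R^n$ be convex bodies. There are $t_1,\dots,t_m>0$ with product $1$, and a random matrix $A\in\mathcal O_k(\bigcap_it_iK_i)$, such that for all $i$, all $\theta\in S^{k-1}$ and all $0<s\le1$,
$$\mathbb P\big(\|A\theta\|_{t_iK_i}\le s\big)\le\mathbb P(\tau\le s)^{n/m}.$$
If $K_i$ is symmetric, the right side can be replaced by $\mathbb P(|\tau|\le s)^{n/m}$.

For one symmetric body, this says that $\|A\theta\|_K$ stochastically dominates $\|\Xi\theta\|_\infty$, the corresponding quantity for the cube.

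**Proof.** Put $d=k-2$ and
$$W(t)=\operatorname{vol}\,\mathcal O_d\Big(\bigcap_it_iK_i\Big),\qquad t\in(0,\infty)^m.$$
This function is positive, nondecreasing in each variable, and homogeneous of degree $nd$. It is therefore continuous. It is also at most a constant times $(\min_it_i)^{nd}$. Hence it attains a maximum on $\{\prod_it_i=1\}$.

Take $t$ to be a maximizer and rename $t_iK_i$ as $K_i$. By maximality and homogeneity,
$$W(1,\dots,1,r,1,\dots,1)\le r^{nd/m}\,W(1,\dots,1)\qquad(r>0).\tag{7}$$

Let $A$ be given by Theorem 4 for $\bigcap_iK_i$, and let $X$ consist of its first $d$ columns. By orthogonal invariance, $A\theta$ has the same law as $Xe_1$.

For each $h\le m$, choose a dense sequence $(b_{hj})_j$ of nonzero vectors in the polar body $K_h^\circ$. Fix $i$ and put $D=\{u\in B^d:u_1\le s\}$. The conditions $X\in\mathcal O_d(\bigcap_hK_h)$ and $\|Xe_1\|_{K_i}\le s$ together are equivalent to
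$$X^{\mathsf T}b_{ij}\in D\quad\text{for all }j,\qquad X^{\mathsf T}b_{hj}\in B^d\quad\text{for all }h\ne i\text{ and all }j.$$
By (4), $D^*=rB^d$ with $r^d=\mathbb P(\tau\le s)$. Since $X$ is uniformly distributed, (6) and (7) give
$$\mathbb P\big(\|Xe_1\|_{K_i}\le s\big)\le\frac{W(1,\dots,r,\dots,1)}{W(1,\dots,1)}\le\mathbb P(\tau\le s)^{n/m}.$$
If $K_i$ is symmetric, use $D=\{u\in B^d:|u_1|\le s\}$ instead. ∎

## 5. Proof of Theorem 1

We need three standard cap estimates. For $0<\alpha\le\pi/2$ and $0<\lambda\le1$,
$$\frac{\sin^{k-1}\alpha}{2k}\le\sigma_k(\alpha)\le\frac{\sin^{k-1}\alpha}2,\qquad\sigma_k(\lambda\alpha)\ge\lambda^{k-1}\sigma_k(\alpha).\tag{8}$$
For the first, project the cap onto its base and use $\kappa_k\le2\kappa_{k-1}$. For the other two, note that $\sigma_k(\alpha)$ is proportional to
$$\int_0^\alpha\sin^{k-2}\varphi\,d\varphi=\sin^{k-1}\alpha\int_0^1\frac{v^{k-2}\,dv}{\sqrt{1-v^2\sin^2\alpha}}.$$
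The last integral is largest at $\alpha=\pi/2$, which gives the second estimate. The third follows from $\sin(\lambda\varphi)\ge\lambda\sin\varphi$.

**Proposition 7.** Let $k\ge3$, $0<\alpha<\pi/2$, and let $K_1,\dots,K_m\subset\mathbb R^n$ be convex bodies. Suppose that
$$n\ge\frac{3m}{\sigma_k(\alpha)}\Big(k\log\frac{4k}\alpha+\log m\Big).\tag{9}$$
Then there are $t_i>0$ and a linear map $A:\mathbb R^k\to\mathbb R^n$ such that
$$|x|\cos\alpha\le\|Ax\|_{t_iK_i}\le|x|\qquad\text{for all }x\in\mathbb R^k\text{ and all }i.$$
If all the bodies are symmetric, half of the right side of (9) suffices.

**Proof.** Take the $t_i$ and the random matrix $A$ from Proposition 6. The upper bound holds almost surely.

Put $\gamma=\alpha/k$ and $\beta=\alpha-\gamma$. The usual volume argument gives a set $\mathcal N\subset S^{k-1}$ such that every point of the sphere is within angle $\gamma$ of $\mathcal N$, and
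$$|\mathcal N|\le\Big(1+\frac1{\sin(\gamma/2)}\Big)^k\le\Big(1+\frac\pi\gamma\Big)^k\le\Big(\frac{4k}\alpha\Big)^k.$$
By (8), $\sigma_k(\beta)\ge(1-1/k)^{k-1}\sigma_k(\alpha)\ge\sigma_k(\alpha)/e$. Proposition 6 and a union bound give
$$\mathbb P\big(\exists\, i,\ \exists\,\theta_0\in\mathcal N:\ \|A\theta_0\|_{t_iK_i}\le\cos\beta\big)\le m\Big(\frac{4k}\alpha\Big)^k\exp\Big(-\frac{n\sigma_k(\alpha)}{em}\Big)<1.$$
In the symmetric case, $\sigma_k(\alpha)$ in the exponent is replaced by $2\sigma_k(\alpha)$. Fix $A\in\mathcal O_k(\bigcap_i t_iK_i)$ outside this event.

Let $\theta\in S^{k-1}$ and fix $i$. Choose $\theta_0\in\mathcal N$ at angle $\varphi\le\gamma$ from $\theta$. There is $b\in(t_iK_i)^\circ$ such that $w=A^{\mathsf T}b$ satisfies $\langle w,\theta_0\rangle>\cos\beta$. Since $|w|\le1$, the component of $w$ orthogonal to $\theta_0$ has length at most $\sin\beta$. Therefore
$$\|A\theta\|_{t_iK_i}\ge\langle w,\theta\rangle\ge\cos\beta\cos\varphi-\sin\beta\sin\varphi=\cos(\beta+\varphi)\ge\cos\alpha.\qquad∎$$

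**Proof of Theorem 1(a).** Proposition 7 for one symmetric body gives
$$N(k,\varepsilon)\le\Big\lceil\frac{3k\log(4k/\alpha)}{2\sigma_k(\alpha)}\Big\rceil\le\frac{2k\log(4k/\alpha)}{\sigma_k(\alpha)}.$$

The lower bound is the classical argument. Suppose that $|x|\cos\alpha\le\|Ax\|_\infty\le|x|$ for a linear map $A:\mathbb R^k\to\mathbb R^n$. The rows $a_i$ of $A$ have length at most $1$, and the $2n$ sets $\{\theta:\pm\langle a_i,\theta\rangle\ge\cos\alpha\}$ cover the sphere. Each lies in a cap of radius $\alpha$, so $2n\sigma_k(\alpha)\ge1$.

For $\varepsilon\le1$ we have $3\varepsilon/4\le\sin^2\alpha\le2\varepsilon$. By (8),
$$(2\varepsilon)^{-(k-1)/2}\le N(k,\varepsilon)\le4k^2\Big(\frac4{3\varepsilon}\Big)^{(k-1)/2}\log\frac{5k}{\sqrt\varepsilon},$$
which implies the stated form. ∎

**Proof of Theorem 1(b).** Apply Proposition 7 to $K_1=K$ and $K_2=B^n$, now with $\cos^2\alpha=1/(1+\varepsilon)$. Then $\sin^2\alpha\ge\varepsilon/2$. By (8), condition (9) holds if the absolute constant $C$ is large enough.

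The map $A$ is injective. For nonzero $z$ in its image $E$,
$$\frac{t_1}{t_2}\cos\alpha\le\frac{\|z\|_K}{|z|}\le\frac{t_1}{t_2\cos\alpha}.$$
The ratio of the two bounds is $1+\varepsilon$. ∎

## 6. Negative moments: proofs of Theorems 2 and 3

Let $d\theta$ denote normalized measure on the sphere. If $A:\mathbb R^k\to\mathbb R^n$ is injective with image $E$, polar integration gives
$$\frac{\operatorname{vol}_k(K\cap E)}{\operatorname{vol}_k(AB^k)}=\frac{\operatorname{vol}_k\{x:Ax\in K\}}{\kappa_k}=\int_{S^{k-1}}\|A\theta\|_K^{-k}\,d\theta.\tag{10}$$
If $A$ is not injective, the last two expressions are infinite.

**Proof of Theorem 2.** Take $A$ from Proposition 6 with $m=1$, and put $F(s)=\mathbb P(|\tau|\le s)$. Since $\|A\theta\|_K\le1$, for every $\theta\in S^{k-1}$ we have
$$\mathbb E\|A\theta\|_K^{-k}=1+\int_0^1ks^{-k-1}\,\mathbb P(\|A\theta\|_K\le s)\,ds\le1+\int_0^1ks^{-k-1}F(s)^n\,ds=:R.$$

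For $k=3$ we have $F(s)=s$, so $R=n/(n-3)$. In general $\tau$ has a bounded density, so $F(s)/s$ is bounded in terms of $k$. Also (8) gives $F(s)\le\exp(-(1-s)^{(k-1)/2}/k)$. Using the first bound for $k+1$ of the factors $F(s)$ and the second for the rest,
$$R-1\le C_k'\int_0^1\exp\Big(-\frac{n-k-1}k\,v^{(k-1)/2}\Big)dv\le C_k\,n^{-2/(k-1)}.$$
By Fubini's theorem, some $A\in\mathcal O_k(K)$ makes the integral in (10) at most $R$. This $A$ is injective, and we take $\mathcal E=AB^k$.

Now let $K=[-1,1]^n$. A symmetric convex set that contains an ellipsoid also contains its centred translate. So we may assume that $\mathcal E=AB^k$, where the rows of $A$ have length at most $1$. Choose $\alpha$ with $\sigma_k(\alpha)=1/(4n)$. Then $\|A\theta\|_\infty\le1$ everywhere on the sphere, and $\|A\theta\|_\infty\le\cos\alpha$ on at least half of it. By (10) and (8), the volume ratio is at least
$$\tfrac12+\tfrac12(\cos\alpha)^{-k}\ge1+\tfrac k4\sin^2\alpha\ge1+\tfrac k4(2n)^{-2/(k-1)}.\qquad∎$$

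**Proof of Theorem 3.** We first construct a random $A\in\mathbb C^{n\times2}$ such that $A\theta$ is uniform on $K$ for every $\theta\in S^3\subset\mathbb C^2$. The construction is that of Section 3.

Suppose first that $K=\{z:|\lambda_j(z)|\le1,\ j\le N\}$, where the $\lambda_j$ are nonzero, pairwise non-proportional complex linear forms. For a basis $I$, let $B_I$ have rows $\lambda_i$, $i\in I$. Put $A_I=B_I^{-1}\Xi=(x,y)$, where $\Xi$ has independent rows uniform on $S^3$. Restrict the law of $A_I$ to the set
$$\{(x,y):|\lambda_j(x)|^2+|\lambda_j(y)|^2\le1\text{ for all }j\},$$
multiply it by $\pi^n|\det B_I|^{-2}$, and sum over $I$. The resulting measure is invariant under right multiplication by unitary matrices.

By (4) with $d=2$, the column $x$ of $A_I$ has density $\pi^{-n}|\det B_I|^2$ on a set containing $K$. For $x$ in the interior of $K$, apply Lemma 5 to the forms $\lambda_j/\sqrt{1-|\lambda_j(x)|^2}$. It shows that the $x$-marginal of our measure is Lebesgue measure on $K$. After normalization, unitary invariance gives the claim for every $\theta$.

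By the Hahn–Banach theorem, a general $K$ is a decreasing intersection of such bodies. We pass to a weak limit as in Section 3.

Now let $Z$ be uniform on $K$. By (10) with $k=4$ and the hypothesis,
$$\int_{S^3}\|A\theta\|_K^{-4}\,d\theta\le\int_{S^3}\|A\theta\|_L^{-4}\,d\theta$$
for every $A\in\mathbb C^{n\times2}$. Both sides are infinite if $A$ is not injective. Taking expectations gives $\mathbb E\|Z\|_K^{-4}\le\mathbb E\|Z\|_L^{-4}$. Polar integration and Hölder's inequality then yield
$$\begin{aligned}
\frac n{n-2}=\mathbb E\|Z\|_K^{-4}\le\mathbb E\|Z\|_L^{-4}
&=\frac n{n-2}\cdot\frac{\kappa_{2n}}{\operatorname{vol}_{2n}(K)}\int_{S^{2n-1}}\|\theta\|_K^{-(2n-4)}\|\theta\|_L^{-4}\,d\theta\\
&\le\frac n{n-2}\Big(\frac{\operatorname{vol}_{2n}(L)}{\operatorname{vol}_{2n}(K)}\Big)^{2/n}.
\end{aligned}$$
Hence $\operatorname{vol}_{2n}(K)\le\operatorname{vol}_{2n}(L)$. ∎

**Remark.** The last paragraph, applied to three or two columns of the matrix in Theorem 4 with $k=3$, also proves the real Busemann–Petty statement for sections of dimension 3 and 2. That result is due to [GBP] and is not claimed as new.
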